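\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand\Ac{{\mathcal A}}
\newcommand\At{{\widetilde{\mathcal A}}}
\newcommand\Bc{{\mathcal B}}
\newcommand\Gc{{\mathcal G}}
\newcommand\Kc{{\mathcal K}}
\newcommand\Uc{{\mathcal U}}
\newcommand\Vc{{\mathcal V}}
\newcommand\Cpx{{\mathbf C}}
\newcommand\Fb{{\mathbf F}}
\newcommand\Nats{{\mathbf N}}
\newcommand\Rats{{\mathbf Q}}
\newcommand\Reals{{\mathbf R}}
\newcommand\Me{{M^{\mathrm e}}}
\newcommand\Mt{{\widetilde M}}
\newcommand\op{^{\mathrm{op}}}
\newcommand\gf{{\mathfrak g}}
\newcommand\eps{\varepsilon}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\id{\operatorname{id}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Aut{\operatorname{Aut}}
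\newcommand\ev{\operatorname{ev}}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Free product decompositions]{Free product decompositions of II$_1$--factors and of their subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a II$_1$--factor with separable predual.
It is shown that $M$ is a nontrivial free product, with one side diffuse, if and only if it has a derivation into the coarse bimodule that is tangent to a deformation of $M*L(\mathbf Z)$ and is not approximately inner.
In this case $M\cong M*L(\Fb_\infty)$.
This analogue of Stallings' theorem applies to algebraic derivations, and to the $q$--Gaussian factors on $2\le d<\infty$ generators for all $-1<q<1$.
It follows that finite index subfactors and extensions of a free product are again free products, whenever the inclusion is defined over a suitable finitely generated subalgebra.
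\end{abstract}

\maketitle

\section{Introduction}

By a theorem of S.\ Popa~\cite{P}, every standard lattice is the standard invariant of a subfactor, and Popa and Shlyakhtenko~\cite{PS} showed that both factors can be taken to be $L(\Fb_\infty)$.
Their construction has a II$_1$--factor $Q$ as a parameter.
K.\ Dykema~\cite{D02} computed its output for arbitrary $Q$, and in finite depth he found inclusions
\begin{equation}\label{eq:Dyk}
Q_{t_1}*\cdots*Q_{t_n}*L(\Fb_b)\;\subset\;Q_{s_1}*\cdots*Q_{s_m}*L(\Fb_a)\;.
\end{equation}
Two questions lie behind such formulas.
Do the numbers $a$ and $b$ matter?
And is it an accident of the construction that the subfactor of a free product is again a free product?

On the first question there has been decisive progress.
OpenAI~\cite{O} proved that all free group factors are isomorphic, and Shlyakhtenko~\cite{S26b} obtained C$^*$--algebraic and relative versions of that theorem.
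These arguments begin with an algebra already known to be a free product, and they compute with free Haar unitaries in it.
The second question asks for something different, namely a way to \emph{recognize} free products.
For groups this is provided by Stallings' theorem~\cite{St}: a finitely generated group $\Gamma$ splits over a finite subgroup exactly when $H^1(\Gamma,\Cpx\Gamma)\ne0$, and this condition is insensitive to finite index.
For II$_1$--factors, derivations into the coarse bimodule are known to force some of the properties of free products, such as primeness and the absence of Cartan subalgebras~\cite{DI}.

In this paper we show that they force the decomposition itself.
Let $M$ be a II$_1$--factor and $S$ a standard semicircular element free from $M$.
Write $\zeta\mapsto\zeta\#S$ for the isometry of $L^2(M\bar\otimes M\op)$ into $L^2(M*W^*(S))$ given by $(a\otimes b\op)\#S=aSb$.
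A derivation $\partial:\Ac\to L^2(M\bar\otimes M\op)$, defined on a weakly dense unital $*$--subalgebra, will be called \emph{integrable} if there are automorphisms $\theta_t$ of $M*W^*(S)$, for $t$ near $0$, such that, in $L^2$,
\begin{equation}\label{eq:int}
\lim_{t\to0}\frac{\theta_t(x)-x}t=\partial x\#S\quad(x\in\Ac),
\qquad
\lim_{t\to0}\frac{\theta_t(S)-S}t\ \text{ exists.}
\end{equation}
It is \emph{approximately inner} if it is a pointwise limit of inner derivations.
Our main result (Theorem~\ref{thm:main}) is that, for $M$ with separable predual, the following are equivalent:
\begin{itemize}
\item $M$ has an integrable derivation that is not approximately inner;
\item $M\cong Q_1*Q_2$ with $Q_1$ diffuse and $Q_2\ne\Cpx$;
\item $M\cong M*L(\Fb_\infty)$.
\end{itemize}
The first condition involves no free independence inside $M$, and the derivation may generate a module of arbitrarily small dimension.

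Derivations given by entire power series are integrable.
Hence (Corollary~\ref{cor:entire}) the factors with algebraic derivations studied by Dabrowski and Ioana~\cite{DI} are free products.
So are the $q$--Gaussian factors on $2\le d<\infty$ generators, for all $-1<q<1$; for small $|q|$ they are free group factors, by~\cite{GS}.
We then show (Theorem~\ref{thm:sub}) that the existence of such a derivation passes up and down finite index inclusions that are defined over its domain.
This answers the second question for those inclusions.
For example, if a finite group acts outerly on $L(\Fb_n)$, $2\le n<\infty$, by polynomial substitutions in a free semicircular system, then the fixed point algebra and the crossed product are free products.
Finally (Theorem~\ref{thm:Dyk}), the numbers $a$ and $b$ in~\eqref{eq:Dyk} play no role.

We do not settle the second question for arbitrary inclusions.
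In particular, we do not decide whether every finite index subfactor of $L(\Fb_\infty)$ is a free group factor.
Nor do we treat closable derivations that are not known to be integrable.

The outer scheme of the proof is taken from~\cite{O}: an automorphism near the identity moves a long word $w$ to nearly $Cw$, where $C$ is a free Haar unitary, and one then substitutes $Cw^{-1}$ for $C$.
The Baire category formulation is Shlyakhtenko's~\cite{S26a,S26b}.
The isomorphism $Q_1*Q_2\cong Q_1*Q_2*L(\Fb_\infty)$ for two diffuse algebras can also be deduced from~\cite{S26b}, and we do not claim it as new.
Our contribution is to produce $w$ and the automorphism from an arbitrary integrable derivation.
We pass to a small corner, where the derivation has large dimension, and take for $w$ the position of a random walk.
The estimates use the martingale approximation of Kipnis and Varadhan~\cite{KV} and, as in~\cite{CS,PT}, affiliated operators.

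The paper is arranged as follows.
In \S\ref{sec:I} we build a space of infinitesimal automorphisms from one integrable derivation, and in \S\ref{sec:II} we find among them the ones we need.
The main theorem is proved in \S\ref{sec:fp}, and \S\ref{sec:sub} is devoted to subfactors.

\section{Integrable derivations, I}\label{sec:I}

In this section we fix notation and construct automorphisms of $M*L(\Fb_\infty)$.
All von Neumann algebras have separable predual and carry a faithful normal tracial state $\tau$, with respect to which free products are taken.

Let $M$ be a II$_1$--factor, let $\Me=M\bar\otimes M\op$ with trace $\Tr=\tau\otimes\tau$, and let $\Uc\supset L^2(\Me)$ be the algebra of operators affiliated with $\Me$.
We write $a\cdot\zeta\cdot b=(a\otimes b\op)\zeta$.
This bimodule structure commutes with right multiplication by $\Me$.
The formula $(a\otimes b\op)^\dagger=b^*\otimes(a^*)\op$ defines a conjugate linear $*$--automorphism of $\Me$, and $(\zeta\#S)^*=\zeta^\dagger\#S$.
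Elements fixed by $\dagger$ are called \emph{real}.
For a unitary $u$ put $\pi(u)=u\otimes(u^*)\op$, which is real and multiplicative in $u$.

For a finite set $X\subset M$, let $\Delta_X$ be the column $(x\otimes1-1\otimes x\op)_{x\in X}$ and let $\Pi_X$ be the projection onto the orthogonal complement of its range.
A column $Z$ over $\Uc$ satisfies $\Pi_XZ=0$ if and only if $Z=\Delta_X\xi$ for some $\xi\in\Uc$.
If the entries of $Z$ lie in $L^2(\Me)$, this is also equivalent to $Z\in\overline{\Delta_XL^2(\Me)}$.
Thus $\partial$ is approximately inner if and only if on each finite set it agrees with an inner derivation into $\Uc$.

\begin{lemma}\label{lem:gen}
Let $p\in M$ be a nonzero projection and $G$ a $\|\cdot\|_2$--dense subgroup of $U(pMp)$.
Then $\pi(G)$ generates the factor $pMp\,\bar\otimes\,(pMp)\op$.
\end{lemma}
\begin{proof}
We may take $p=1$.
The algebra generated contains $\pi(u)$ for all $u\in U(M)$.
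For a projection $e$, the operator $\pi(ie+1-e)$ has $e\otimes(1-e)\op$ as a spectral projection.
If $e=\sum e_i$ with the $\tau(e_i)$ small, then $\sum e_i\otimes(1-e_i)\op$ is close to $e\otimes1$.
The second leg is obtained in the same way.
\end{proof}

From now on let $\partial$ be integrable, with $\theta_t$ as in~\eqref{eq:int}, and let $B$ be the algebra of elements of $M$ fixed by every $\theta_t$.
We enlarge $\Ac$ to the set of all $x\in M$ for which $t^{-1}(\theta_t(x)-x)$ converges to an element of $L^2(\Me)\#S$.
Since $\theta_t\to\id$ pointwise, $\Ac$ is still a $*$--algebra and $\partial$ a derivation, with $\partial(x^*)=(\partial x)^\dagger$.
The identity $\theta_t(x^{-1})-x^{-1}=-\theta_t(x^{-1})(\theta_t(x)-x)x^{-1}$ shows that $\Ac$ is closed under inverses.
If $x=x^*\in\Ac$, then Duhamel's formula gives $e^{isx}\in\Ac$ and $\|\theta_t(e^{isx})-e^{isx}\|_2\le|s|\,\|\theta_t(x)-x\|_2$.
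By Fourier inversion, $\varphi(x)\in\Ac$ for all $\varphi\in C_c^\infty(\Reals)$.
By Kaplansky's theorem, the unitary group $U(\Ac)$ is dense in $U(M)$.

Let $S_0,S_1,\ldots$ be a free standard semicircular family, free from $M$.
Put
\[
\Mt=M*W^*(S_0,S_1,\ldots)\cong M*L(\Fb_\infty),
\]
and let $\At$ be the algebra generated by $\Ac$ and the $S_i$.
Let $\Aut_B(\Mt)$ be the group of automorphisms fixing $B$ pointwise, with the topology of pointwise $L^2$ convergence.
Denote by $\gf$ the set of maps $\delta:\At\to L^2(\Mt)$ of the form
\[
\delta x=\lim_{t\to0}t^{-1}(\rho_t(x)-x),\qquad\rho_t\in\Aut_B(\Mt).
\]
It is enough that the limit exist on generators of $\At$; then $\rho_t\to\id$ and $\delta$ is a $*$--derivation.
Composing and reparametrizing paths shows that $\gf$ is a real vector space.
We extend $\pi$ linearly to the real group ring $\Reals[U(\Ac)]$.

\begin{lemma}\label{lem:kappa}
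There are a constant $K$ and a real linear map $\kappa:\Reals[U(\Ac)]\to L^2(M)$ satisfying
\begin{equation}\label{eq:kappa}
\|\kappa(u)\|_2\le K+2\|(\id\otimes\tau)(\partial u^*)\|_2\qquad(u\in U(\Ac))
\end{equation}
and having the following property.
For all $T\in\Reals[U(\Ac)]$, $m\in\Nats$ and $\eta>0$ there is $\delta\in\gf$ with
\begin{gather*}
\delta x=\big((\partial x)\pi(T)\big)\#S_0\quad(x\in\Ac),\\
\|\delta S_0-\kappa(T)\|_2<\eta,\qquad\delta S_1=\cdots=\delta S_m=0 .
\end{gather*}
\end{lemma}
\begin{proof}
By linearity we may take $T=u\in U(\Ac)$.
Let $\gamma$ be the automorphism of $M*W^*(S)$ that fixes $M$ and sends $S$ to $uSu^*$.
The derivative of $\gamma\theta_t\gamma^{-1}$ at $x\in\Ac$ is $((\partial x)\pi(u))\#S$.
If $S'$ denotes the second limit in~\eqref{eq:int}, then the derivative at $S$ is
\[
Y=\gamma\big((\partial u^*\#S)Su+u^*S'u+u^*S(\partial u\#S)\big).
\]
Put $\kappa(u)=E_M(Y)$.
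The first term contributes $(\id\otimes\tau)(\partial u^*)u$ and the third contributes its adjoint.
This gives~\eqref{eq:kappa} with $K=\|S'\|_2$.

Now choose an orthonormal basis $s_1,\ldots,s_r$ of the real span of $S_0$ and $S_{m+1},\ldots,S_{m+r-1}$ such that $S_0=r^{-1/2}\sum_as_a$.
Let $\gamma\theta_t\gamma^{-1}$ act on $M*W^*(s_a)$, and extend it by the identity on the other $s_b$ and the remaining $S_i$.
Call its derivative $\delta_a\in\gf$, and put $\delta=r^{-1/2}\sum_a\delta_a$.
Then $\delta$ has the required values on $\Ac$ and on $S_1,\ldots,S_m$, and $\delta S_0=r^{-1}\sum_aY_a$, where $Y_a$ is the copy of $Y$ in $L^2(M*W^*(s_a))$.
The vectors $Y_a-\kappa(u)$ are mutually orthogonal.
Hence $\|\delta S_0-\kappa(u)\|_2\le r^{-1/2}\|Y\|_2$, and we take $r$ large.
\end{proof}

Elements of $\gf$ need not generate flows.
The following substitute is enough.

\begin{lemma}\label{lem:trotter}
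Given $\delta\in\gf$ and $t>0$, there are $\Theta_n\in\Aut_B(\Mt)$ such that $\limsup\|\Theta_n(x)-x\|_2\le t\|\delta x\|_2$ for all $x\in\At$, and
\[
\limsup\|\Theta_n(w)-e^{itH}w\|_2\le t\|\delta w-iHw\|_2+2t\|H-H'\|_2+t^2\|\delta H'\|_2
\]
for all unitaries $w\in\At$, all $H=H^*\in\Mt$ and all $H'\in\At$.
\end{lemma}
\begin{proof}
Let $\rho=\rho_{t/n}$ and $\Theta_n=\rho^n$.
The first claim follows from $\|\rho^l(x)-x\|_2\le l\|\rho(x)-x\|_2$.
The same inequality gives, uniformly for $l\le n$,
\[
\|\rho^l(H)-H\|_2\le2\|H-H'\|_2+t\|\delta H'\|_2+o(1).
\]
Write $\rho(w)=e^{itH/n}w+z$, so that $\|z\|_2=\frac tn\|\delta w-iHw\|_2+o(\frac1n)$.
Then $\rho^{l+1}(w)=e^{it\rho^l(H)/n}\rho^l(w)+\rho^l(z)$, whence
\[
\|\rho^{l+1}(w)-e^{itH/n}\rho^l(w)\|_2\le\tfrac tn\|\rho^l(H)-H\|_2+\|z\|_2 .
\]
Summing over $l<n$ proves the second claim.
\end{proof}

\section{Integrable derivations, II}\label{sec:II}

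We keep the notation of \S\ref{sec:I} and assume in addition that $\partial$ is not approximately inner.
Fix a finite set $X\subset\Ac$ such that the column $R=\Pi_X(\partial x)_{x\in X}$ is nonzero, and let $\beta>0$ be the trace of its right support.
The goal of this section is the following result.

\begin{prop}\label{prop:steer}
There is a constant $C_0$, depending only on $\beta$, such that for every integer $k\ge2$ some projection $p\in M$ of trace $1/k$ has the following property.
For every finite set $F\subset\At$ and every $\eta>0$, there are $\delta\in\gf$ and $w\in U(\Ac)$ with $w-1\in pMp$ and
\[
\|\delta x\|_2<\eta\quad(x\in F),\qquad\|\delta w-i\,pS_0p\,w\|_2\le C_0k^{-2}.
\]
\end{prop}

Note that $\|pS_0p\|_2=k^{-1}$, so the error is relatively small when $k$ is large.

We first choose the corner.
The algebra $\Ac$ need not contain any nontrivial projection, so we proceed as follows.
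Take $y=y^*\in\Ac$ whose distribution is close to Lebesgue measure on $[0,1]$, and a number $\lambda$ slightly less than $1/k$ that is not an eigenvalue of $y$.
Put $p_0=1_{(-\infty,\lambda)}(y)$ and $P=p_0\otimes p_0\op$.
We can arrange that $p_0\le p$ for a projection $p$ of trace $1/k$ with
\begin{equation}\label{eq:pp}
\|p\otimes p\op-P\|_2\le k^{-2}.
\end{equation}
By smooth functional calculus there are positive $f,f'\in\Ac$ with supports $p_0$ and $1-p_0$, respectively.

Let $\Ac_0\subset\Ac$ be a countable, weakly dense, unital $*$--algebra over $\Rats(i)$ containing $X$ and $f$.
Let $G\subset U(\Ac)$ be the group generated by the Cayley transforms $(1+ix)(1-ix)^{-1}$ of the self-adjoint elements $x\in f\Ac_0f$.
Then $v-1\in p_0Mp_0$ for $v\in G$, and $Gp_0$ is dense in $U(p_0Mp_0)$.
So $P$ commutes with $\pi(G)$, and by Lemma~\ref{lem:gen}
\begin{equation}\label{eq:erg}
\pi(G)P\ \text{ generates the II$_1$--factor }P\Me P .
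\end{equation}

For $v\in G$ put $c(v)=-i\,\partial v\cdot v^*$.
Then $c(v)$ is real and $c(uv)=c(u)+\pi(u)c(v)$.
For $\delta$ as in Lemma~\ref{lem:kappa} we have
\begin{equation}\label{eq:dw}
\delta v=i\big((c(v)\pi(T))\#S_0\big)v .
\end{equation}
Choose a symmetric probability measure $\mu$ on $G$, of full support, such that $c$ belongs to $\Kc=L^2(G,\mu;L^2(\Me))$.
Define $d:L^2(\Me)\to\Kc$ by $(d\xi)(v)=\xi-\pi(v)\xi$.
If $g\in\Kc$ is a cocycle, then $-\pi(v)^*g(v)=g(v^{-1})$, and so $d^*g=2\sum_v\mu(v)g(v)$.
Let $h$ be the orthogonal projection of $c$ onto $\ker d^*$.
It is a real cocycle of mean zero, and $c-h$ lies in the closure of the range of $d$.
Put
\[
\Lambda=\sum_v\mu(v)h(v)^*h(v)\in L^1(\Me)_+ .
\]

\begin{lemma}\label{lem:dim}
We have $Ph(v)=h(v)$ for all $v\in G$, and the support of $\Lambda$ has trace at least $\beta$.
\end{lemma}
\begin{proof}
Differentiating $f'(v-1)=0$ gives $f'\cdot c(v)=i(\partial f'-\partial f'\cdot v^*)$.
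Multiplying by $1-p_0$ on the left, we see that $f'\cdot c=d\xi$ with $\xi=i(1-p_0)\cdot\partial f'$.
Since $f'\otimes1$ commutes with $\pi(G)$, it follows that $f'\cdot h=0$, that is, $p_0\cdot h=h$.
Applying $\dagger$ gives $h\cdot p_0=h$.

Let $e$ be the kernel projection of $\Lambda$.
It suffices to show that $Re=0$.
Since $h(v)e=0$ for all $v$, the cocycle $v\mapsto c(v)e$ is a pointwise limit of coboundaries.
Hence, on any finite subset of $G$, the derivation $x\mapsto(\partial x)e$ agrees with an inner derivation into $\Uc$.
A derivation that vanishes on the Cayley transform of $x$ vanishes on $x$.
Therefore, given $a_1,\ldots,a_r\in\Ac_0f$, there is $\xi\in\Uc$ such that
\[
D(x)=(\partial x)e-(x\cdot\xi-\xi\cdot x)
\]
vanishes on all the elements $a_i^*xa_l$ with $x\in X\cup\{1\}$.
Put $b=\sum a_ia_i^*$.
Expanding $\sum_{i,l}a_i\cdot D(a_i^*xa_l)\cdot a_l^*=0$ gives
\[
\xi'\cdot xb+b\cdot D(x)\cdot b+bx\cdot\xi''=0\qquad(x\in X\cup\{1\}),
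\]
where $\xi'=\sum a_i\cdot D(a_i^*)$ and $\xi''=\sum D(a_l)\cdot a_l^*$.
Let $q$ be the support of $b$ and $b^{-1}$ its inverse on $q$, an affiliated operator.
With $\zeta'=-b^{-1}\cdot\xi'$ and $\zeta=\xi''\cdot b^{-1}$ we obtain
\[
q\cdot D(x)\cdot q=\zeta'\cdot xq-qx\cdot\zeta\quad(x\in X),\qquad\zeta'\cdot q=q\cdot\zeta .
\]
Call the trace of the support of an element of $\Uc$ its rank.
Deleting one occurrence of $q$ in these formulas changes the rank by at most $\tau(1-q)$.
Thus $D(x)-(\zeta\cdot x-x\cdot\zeta)$ has rank at most $6\tau(1-q)$ for $x\in X$.
Since $\Pi_X$ annihilates inner derivations, $Re$ has rank at most $6|X|\tau(1-q)$.
The join of the left supports of all elements of $\Ac_0f$ is central and nonzero, hence equal to $1$.
So $\tau(1-q)$ can be made arbitrarily small, and $Re=0$.
\end{proof}

Let $E_G$ be the trace preserving expectation of $\Me$ onto the relative commutant of $\pi(G)$.
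Given a bounded function $\omega:G\to\Me$ and $g\in\Kc$, put
\[
A_\omega=\sum_v\mu(v)h(v)\omega(v),\qquad
b_\omega(g)=\sum_{v,v'}\mu(v)\mu(v')\|g(v)\omega(v')\|_2^2 .
\]

\begin{lemma}\label{lem:control}
There is a function $\sigma:G\to\Reals[U(\Ac)]$, with finitely many values and mean zero, such that $\omega=\pi\circ\sigma$ satisfies
\[
\|E_G(A_\omega)-P\|_2<\Tr(P),\qquad b_\omega(h)<2\Tr(P)^2/\beta .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dim}, $\Lambda$ has a spectral projection $q$, belonging to a compact subinterval of $(0,\infty)$, with $\Tr(q)>\beta/2$.
Put $Y=\Lambda^{-1}q$.
Each $h(v)q$ is bounded, because $\mu(v)qh(v)^*h(v)q\le\Lambda q$.
Choose a finite set $V\subset G$ so large that
\[
\nu:=\sum_{v\in V}\mu(v)\Tr\big(h(v)Yh(v)^*\big)>\beta/2 ;
\]
this is possible because the sum over all of $G$ equals $\Tr(q)$.
Let $\omega_0(v)=\nu^{-1}\Tr(P)\,Yh(v)^*$ for $v\in V$, and $\omega_0(v)=0$ otherwise.
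Then $A_{\omega_0}$ lies in $P\Me P$ and has trace $\Tr(P)$, so $E_G(A_{\omega_0})=P$ by~\eqref{eq:erg}.
Since $Y\Lambda Y=Y$, we have $b_{\omega_0}(h)=\Tr(P)^2/\nu$.

Each $\omega_0(v)$ is real.
By Lemma~\ref{lem:gen}, Kaplansky's theorem and averaging with $\dagger$, it is a bounded strong$^*$ limit of elements of $\pi(\Reals[U(\Ac)])$.
Close approximants, for $v\in V$, satisfy the two inequalities.
Finally, subtract the mean.
This does not change $A_\omega$, since $h$ has mean zero, and it does not increase $b_\omega(h)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steer}]
Let $v_1,v_2,\ldots$ be independent random elements of $G$ with law $\mu$, and put $w_0=1$, $w_n=v_1\cdots v_n$.
Write $\tn{\cdot}$ for the $L^2$--norm of a random vector.
With $\sigma$ and $\omega$ as in Lemma~\ref{lem:control}, and for $g\in\Kc$ of mean zero, put
\[
T_n=\frac1n\sum_{i=1}^n\sigma(v_i)w_{i-1}^{-1},\qquad
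J_n(g)=\sum_{i=1}^n\pi(w_{i-1})g(v_i).
\]
Both are sums of martingale differences.
So, with $\ell=\max_v\|\omega(v)\|$,
\begin{equation}\label{eq:mart}
\tn{\xi\pi(T_n)}\le\ell n^{-1/2}\|\xi\|_2\quad(\xi\in L^2(\Me)),\qquad
\tn{J_n(g)}=n^{1/2}\|g\| .
\end{equation}
We will take $w=w_n$ and $T=T_n$ for a suitable outcome and a large $n$.

\smallskip\noindent
\emph{Step 1: martingale approximation of $c(w_n)$.}
Let $\xi_n=(n^{-1}+d^*d)^{-1}d^*c$.
By the spectral theorem and dominated convergence,
\[
c-d\xi_n=(1+ndd^*)^{-1}c\to h,\qquad
n^{-1}\|\xi_n\|_2^2=\langle ndd^*(1+ndd^*)^{-2}c,c\rangle\to0 .
\]
The cocycle $c-d\xi_n$ has mean $\frac12d^*(c-d\xi_n)=\xi_n/2n$.
Thus $g_n=c-d\xi_n-\xi_n/2n$ has mean zero, $g_n\to h$, and
\begin{equation}\label{eq:KV}
c(w_n)=J_n(g_n)+Z_n\xi_n,\qquad Z_n=1-\pi(w_n)+\frac1{2n}\sum_{i=1}^n\pi(w_{i-1}).
\end{equation}
Note that $\|Z_n\|\le3$.
In particular, $\tn{c(w_n)-J_n(h)}=o(n^{1/2})$.

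\smallskip\noindent
\emph{Step 2: we show that}
\begin{equation}\label{eq:step2}
\limsup_n\tn{c(w_n)\pi(T_n)-P}\le(1+2\beta^{-1/2})\Tr(P).
\end{equation}
By~\eqref{eq:mart}, $\tn{Z_n\xi_n\pi(T_n)}\le3\ell n^{-1/2}\|\xi_n\|_2\to0$.
For $g$ of mean zero,
\[
J_n(g)\pi(T_n)=\frac1n\sum_{i,l=1}^n\pi(w_{i-1})g(v_i)\omega(v_l)\pi(w_{l-1})^* .
\]
The part with $i<l$ is a sum of martingale differences indexed by $l$.
Conditioning on $v_l$ and using orthogonality in $i$, we find that the $l$th difference has squared norm $n^{-2}(l-1)b_\omega(g)$.
So this part has norm at most $(b_\omega(g)/2)^{1/2}$.
The same holds for the part with $i>l$, with the roles of the indices reversed.
The diagonal part has norm at most $\ell\|g\|$.
Hence $\tn{J_n(g)\pi(T_n)}\le3\ell\|g\|$, and we may replace $g_n$ by $h$ in~\eqref{eq:KV}.

For $g=h$ the two off-diagonal parts contribute at most $2\beta^{-1/2}\Tr(P)$.
The diagonal part differs from $n^{-1}\sum_i\Ad\pi(w_{i-1})(A_\omega)$ by a martingale term of norm $O(n^{-1/2})$.
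The operator $W=\sum_v\mu(v)\Ad\pi(v)$ is a self-adjoint contraction of $L^2(\Me)$ whose fixed space is the range of $E_G$.
With $A'=A_\omega-E_G(A_\omega)$ we therefore have
\[
\tn{n^{-1}\textstyle\sum_i\Ad\pi(w_{i-1})(A')}^2=n^{-2}\sum_{i,l}\langle W^{|i-l|}A',A'\rangle\to0 .
\]
So the diagonal part tends to $E_G(A_\omega)$, and~\eqref{eq:step2} follows from Lemma~\ref{lem:control}.

\smallskip\noindent
\emph{Step 3: we show that $\tn{\kappa(T_n)}\to0$.}
The terms $\kappa(\sigma(v_i)w_{i-1}^{-1})$ are martingale differences, and $\sigma$ involves only finitely many unitaries.
So it suffices to prove that $\tn{\kappa(aw_n^{-1})}=o(n^{1/2})$ for each fixed $a\in U(\Ac)$.
Let $\Phi:L^2(\Me)\to L^2(M)$ be the contraction $\Phi(\zeta)=(\id\otimes\tau)(\zeta\cdot a^*)$.
Since $\partial w=-iw\cdot c(w^{-1})$ for $w\in G$,
\[
\|(\id\otimes\tau)(\partial(wa^*))\|_2\le\|\Phi(c(w^{-1}))\|_2+\|\partial a^*\|_2 .
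\]
Now $w_n^{-1}$ and $w_n$ have the same law.
By~\eqref{eq:kappa} and Step~1, it remains to show that
\[
n^{-1}\tn{\Phi(J_n(h))}^2=n^{-1}\sum_{i=1}^n\tn{\Phi(\pi(w_{i-1})h(v_i))}^2\to0 .
\]
By Lemma~\ref{lem:dim} and dominated convergence, we need only show that the Ces\`aro means of $\tn{\Phi(\pi(w_i)\zeta)}^2$ tend to $0$ for each $\zeta\in PL^2(\Me)$.
By density we may take $\zeta=x\otimes z\op$ with $z=zp_0$.
Put $z'=p_0a^*z\in p_0Mp_0$.
For $w\in G$,
\[
\|\Phi(\pi(w)\zeta)\|_2^2=\|x\|_2^2\,|\tau(w^*z')|^2=\|x\|_2^2\,\Tr\big(\pi(w)^*(z'\otimes(z'^*)\op)\big).
\]
The expectation of $\pi(w_i)^*$ is the $i$th power of $\sum_v\mu(v)\pi(v)$.
The Ces\`aro means of these powers converge strongly to the projection onto the vectors fixed by $\pi(G)$.
By~\eqref{eq:erg} there is no such nonzero vector in $PL^2(\Me)$, and the claim follows.

\smallskip
To conclude, note that $F$ lies in the algebra generated by a finite set $F_0\subset\Ac$ and some $S_0,\ldots,S_m$.
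By~\eqref{eq:mart}, Steps~2 and~3 and Chebyshev's inequality, for large $n$ there is an outcome for which $\|\kappa(T_n)\|_2$ and the norms $\|(\partial x)\pi(T_n)\|_2$, $x\in F_0$, are as small as we like, while
\[
\|c(w_n)\pi(T_n)-P\|_2\le(3+4\beta^{-1/2})k^{-2}.
\]
Let $\delta$ be given by Lemma~\ref{lem:kappa} for $T_n$.
By the Leibniz rule, $\delta$ is as small as we like on $F$.
By~\eqref{eq:dw} and~\eqref{eq:pp}, the proposition holds with $C_0=4+4\beta^{-1/2}$.
\end{proof}

\section{Free products}\label{sec:fp}

In this section we prove the main theorem and show that derivations given by power series are integrable.
Until the end of the proof of Theorem~\ref{thm:main} we keep the hypotheses of \S\ref{sec:II}.

Given $k$, take $p$ from Proposition~\ref{prop:steer} and matrix units $(e_{ij})_{1\le i,j\le k}$ in $M$ with $e_{11}=p$.
Write $M=M_k(\Cpx)\otimes Q$.
Let $b_1=k^{1/2}e_{11},b_2,\ldots,b_{k^2}$ be a self-adjoint orthonormal basis of $M_k(\Cpx)$ for the normalized trace, and expand
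\begin{equation}\label{eq:entries}
S_m=k^{-1}\sum_{a=1}^{k^2}b_a\otimes s_{m,a} .
\end{equation}
By the matrix model for semicircular elements~\cite{V90,D93}, the $s_{m,a}$ form a free standard semicircular family, free from $Q$.
If $N$ is the factor they generate, then $\Mt=M_k(\Cpx)\otimes(Q*N)$.
Every automorphism of $Q*N$ fixing $Q$ thus gives an automorphism of $\Mt$ fixing $M$.
Let $C_{m,a}$ be a Haar unitary generating $W^*(s_{m,a})$, given by one fixed function of $s_{m,a}$.

\begin{lemma}\label{lem:capture}
For every $\eps>0$ there is $k$ with the following property.
For every $C=C_{m,a}$ and every neighborhood $\Vc$ of the identity in $\Aut_B(\Mt)$, there are $\Theta\in\Vc$ and $w\in U(Q)$ with $\|\Theta(w)-Cw\|_2<\eps$.
\end{lemma}
\begin{proof}
If $s$ is standard semicircular, the distribution of $e^{its}$ tends to Haar measure as $t\to\infty$.
Fix $t$ such that $e^{its}$ is within $\eps/4$ of a Haar unitary in $W^*(s)$, and then fix $k>4tC_0/\eps$.
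Let $s=s_{0,1}$.
Haar unitaries in the factor $N$ are approximately conjugate, so $\|ue^{its}u^*-C\|_2<\eps/2$ for some $u\in U(N)$.
Let $\gamma$ be the automorphism that is the identity on $M$ and $\Ad u$ on $N$.
Conjugating by $\gamma$, we see that it suffices to find, in any neighborhood of the identity, $\Theta$ with $\|\Theta(w)-e^{its}w\|_2<\eps/2$ for some $w\in U(Q)$.

Put $H=pS_0p=k^{-1/2}e_{11}\otimes s$ and choose $H'\in\At$ very close to $H$.
Apply Proposition~\ref{prop:steer} with $\eta$ small and $F$ large, containing $H'$, and then Lemma~\ref{lem:trotter} with time $tk^{1/2}$.
We obtain $\Theta$, as near the identity as we like, and a unitary $w'\in1+pMp$ such that
\[
\|\Theta(w')-\exp(it\,e_{11}\otimes s)w'\|_2\le tC_0k^{-3/2}+\eta',
\]
where $\eta'$ is as small as we like.
Put $w=\sum_ie_{i1}w'e_{1i}\in U(Q)$.
We have $\|\sum_ie_{i1}ze_{1i}\|_2\le k^{1/2}\|z\|_2$ for all $z$, and $\Theta$ nearly fixes the $e_{ij}$.
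So $\|\Theta(w)-e^{its}w\|_2$ exceeds $tC_0/k<\eps/4$ by an arbitrarily small amount at most.
\end{proof}

\begin{thm}\label{thm:main}
For a II$_1$--factor $M$ with separable predual, the following are equivalent.
\begin{enumerate}
\item[(i)] $M$ has an integrable derivation that is not approximately inner.
\item[(ii)] $M\cong Q_1*Q_2$ with $Q_1$ diffuse and $Q_2\ne\Cpx$.
\item[(iii)] $M\cong M*L(\Fb_\infty)$.
\end{enumerate}
If {\rm(i)} holds with $\theta_t$ as in~\eqref{eq:int}, then the inclusion $M\subset M*L(\Fb_\infty)$ is a pointwise $L^2$ limit of isomorphisms onto $M*L(\Fb_\infty)$, each fixing every element of $M$ that is fixed by all $\theta_t$.
\end{thm}
\begin{proof}
Clearly (iii) implies (ii).
Assume (ii).
As in~\cite{IPP}, let $\theta_t$ be the identity on $Q_1*W^*(S)$ and $\Ad e^{itS}$ on $Q_2$.
Its derivative on the algebraic free product is given by
\begin{equation}\label{eq:lib}
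\partial x=0\quad(x\in Q_1),\qquad\partial x=i(1\otimes x\op-x\otimes1)\quad(x\in Q_2).
\end{equation}
Take $x_1=x_1^*\in Q_1$ without eigenvalues and $x_2\in Q_2\setminus\Cpx$.
Since $x_1\otimes1-1\otimes x_1\op$ is injective, an inner derivation into $\Uc$ that vanishes at $x_1$ is zero.
As $\partial x_2\ne0$, this proves (i).

Now assume (i).
We first prove the following claim.

\smallskip\noindent
\emph{For every finite $F\subset M$, every $m_0\in\Nats$ and every $\eps_0>0$, there is $\psi\in\Aut_B(\Mt)$ such that $\|\psi(x)-x\|_2<\eps_0$ for $x\in F$, and such that $S_0,\ldots,S_{m_0}$ lie within $3\eps_0$ of $\psi(M)$.}

\smallskip
Choose a Laurent polynomial $\varphi$, independent of $k$, with $\|\varphi(C_{m,a})-s_{m,a}\|_2<\eps_0$.
Choose $\eps$ so that $\|\varphi(u)-\varphi(u')\|_2<\eps_0$ for unitaries $u,u'$ with $\|u-u'\|_2<2\eps$, and take $k$ from Lemma~\ref{lem:capture}.
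List the $C_{m,a}$ with $m\le m_0$ as $C_1,\ldots,C_r$.

For a given $l$, take $\Theta$ and $w_l$ from that lemma with $C=C_l$.
Let $\alpha$ be the automorphism that sends $C_l$ to $C_lw_l^*$ and fixes $M$ and all the other $C_{m,a}$.
Then $\psi_l=\alpha\Theta$ satisfies $\|\psi_l(w_l)-C_l\|_2<\eps$.
Moreover, $\psi_l$ can be made to move any prescribed finite set of elements of $M$, and the $C_{l'}$ with $l'\ne l$, as little as we like.
Choose $\psi_1,\ldots,\psi_r$ in this order, so that $\psi_l$ nearly fixes $F$, the $e_{ij}$, the unitaries $w_1,\ldots,w_{l-1}$ and $C_{l+1},\ldots,C_r$.
Then $\psi=\psi_1\cdots\psi_r$ nearly fixes $F$ and the $e_{ij}$, and $\|\psi(w_l)-C_l\|_2<2\eps$ for all $l$.

Returning to double indices, put $x_m=k^{-1}\sum_ab_a\otimes\varphi(w_{m,a})\in M$.
Let $y_{m,a}$ be the conditional expectation of $\psi(\varphi(w_{m,a}))$ onto $Q*N$, so that $\|y_{m,a}-s_{m,a}\|_2<2\eps_0$.
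By~\eqref{eq:entries} and orthogonality of the $b_a$, the element $k^{-1}\sum_ab_a\otimes y_{m,a}$ is within $2\eps_0$ of $S_m$.
The expectation onto $Q*N$ is $z\mapsto k^{-1}\sum_{i,j}e_{ij}ze_{ji}$.
So that element is within $\eps_0$ of $\psi(x_m)$ once $\psi$ moves the $e_{ij}$ little enough, and how little does not depend on the $w_{m,a}$.
This proves the claim.

Any $z\in\Mt$ is approximated by a polynomial in finitely many elements of $M$ and finitely many $S_m$.
In this polynomial, replace each $x\in M$ by $\psi(x)$ and each $S_m$ by $E_{\psi(M)}(S_m)$, which has norm at most $2$.
The claim then shows that $\psi$ can be chosen arbitrarily near the identity on $F$ and with $z$ arbitrarily near $\psi(M)$.

The trace preserving embeddings $M\to\Mt$ form a Polish space under pointwise $L^2$ convergence.
Let $\mathcal X$ be the closure in it of $\{\psi|_M:\psi\in\Aut_B(\Mt)\}$.
For $z\in\Mt$ and $n\in\Nats$, the set of $\iota\in\mathcal X$ with $\operatorname{dist}_2(z,\iota(M))<1/n$ is open.
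It is also dense: to approximate $\psi_0|_M$, apply the preceding paragraph to $\psi_0^{-1}(z)$ and use $\psi_0\psi$.
By Baire's theorem, a dense set of $\iota\in\mathcal X$ have $L^2$--dense range.
The range is a von Neumann algebra, so these $\iota$ are onto.
This proves (iii) and the last assertion.
\end{proof}

\begin{cor}\label{cor:rescale}
If $n\ge2$ and $Q(1),\ldots,Q(n)$ are II$_1$--factors, then for all $t>0$
\[
\big(Q(1)*\cdots*Q(n)\big)_t\cong Q(1)_t*\cdots*Q(n)_t .
\]
Moreover, the conditions of Theorem~\ref{thm:main} are invariant under rescaling.
\end{cor}
\begin{proof}
The factor $L(\Fb_\infty)$ is a free product of infinitely many copies of the hyperfinite II$_1$--factor~\cite{D94}.
The rescaling of a free product of infinitely many II$_1$--factors is the free product of their rescalings~\cite{DR00}.
Hence
\begin{equation}\label{eq:resc}
\big(Q(1)*\cdots*Q(n)*L(\Fb_\infty)\big)_t\cong Q(1)_t*\cdots*Q(n)_t*L(\Fb_\infty)
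\end{equation}
for every $n\ge1$.
For $n\ge2$, Theorem~\ref{thm:main} removes $L(\Fb_\infty)$ from both sides.
The case $n=1$ gives the last assertion.
\end{proof}

We turn to examples, and no longer enlarge domains.
Let $\Ac$ be a weakly dense unital $*$--subalgebra of $M$ generated by self-adjoint elements $X_1,\ldots,X_d$.
Let $\widehat\Ac\subset M$ be the set of sums $\sum_\nu a_\nu X^\nu$, over words $\nu$, such that $\sum|a_\nu|r^{|\nu|}<\infty$ for all $r>0$.
Define $\widehat\Ac^{\mathrm e}\subset\Me$ in the same way, using series in the elements $X^\nu\otimes(X^{\nu'})\op$.
These algebras do not depend on the choice of generators.
We call a derivation $\partial:\Ac\to\widehat\Ac^{\mathrm e}$ \emph{entire} if $\partial(x^*)=(\partial x)^\dagger$ and there is $j\in\widehat\Ac$ with
\begin{equation}\label{eq:conj}
\Tr(\partial x)=\tau(jx)\qquad(x\in\Ac).
\end{equation}
The algebraic derivations of~\cite{DI} are those for which all the series are finite.
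For them the next result is due to Shlyakhtenko~\cite{S09}, following Voiculescu~\cite{V02}, and the same method applies in general.

\begin{prop}\label{prop:entire}
Entire derivations are integrable.
\end{prop}
\begin{proof}
Consider formal series in letters $x_1,\ldots,x_d,s$, with norms $\|\sum a_\nu\nu\|_r=\sum|a_\nu|r^{|\nu|}$.
Let $\ev$ denote evaluation at $X_1,\ldots,X_d,S$, and fix $r_0>\max(2,\|X_1\|,\ldots,\|X_d\|)$.
Let $D$ be the formal derivation for which $Dx_i$ and $Ds$ are entire series representing $\partial X_i\#S$ and $-j$.
Since $j=j^*$, we may take these series to be self-adjoint.

We claim that $\tau\circ\ev\circ D=0$.
By continuity it suffices to consider a word $y=a_0Sa_1\cdots Sa_n$ with $a_i\in\Ac$.
Write $y$ around a circle.
The trace of such a word is a sum over the noncrossing pairings of the letters $S$.
Each pairing contributes the product, over the regions it cuts out, of the trace of the product of the $a_i$ in that region.
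Apply this to $\sum_i\tau(a_0S\cdots(\partial a_i\#S)\cdots Sa_n)$.
Fix the old letter, say the $l$th, with which the new $S$ is paired, and fix the pairing of the other old letters.
The new chord divides the region containing the $l$th letter in two.
Summing over the $a_i$ in that region gives $\Tr(\partial z)=\tau(jz)$, where $z$ is their product read from the $l$th letter.
So the total is the sum over $l$ of the trace of $y$ with its $l$th $S$ replaced by $j$.
This cancels the terms coming from $Ds$, proving the claim.

Since $n(r')^{n-1}\le r^n/(r-r')$, there is $K$ such that $\|Dy\|_{r'}\le K\|y\|_r/(r-r')$ for $r_0\le r'<r\le2r_0$.
Hence $\|D^ny\|_{r'}\le(Kn/(r-r'))^n\|y\|_r$, and $e^{tD}$ converges from $\|\cdot\|_r$ to $\|\cdot\|_{r'}$ when $|t|<(r-r')/eK$.
For small $t$, the map $\ev\circ e^{tD}$ is thus a $*$--homomorphism with $\tau\circ\ev\circ e^{tD}=\tau\circ\ev$.
It therefore induces a trace preserving endomorphism $\theta_t$ of $M*W^*(S)$, with $\theta_t(\ev y)=\ev(e^{tD}y)$ whenever $\|y\|_{3r_0/2}<\infty$.
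Taking $y=e^{-tD}x_i$ and $y=e^{-tD}s$ shows that $\theta_t$ is onto.
The limits~\eqref{eq:int} hold even in norm.
\end{proof}

\begin{cor}\label{cor:entire}
\leavevmode
\begin{enumerate}
\item[(A)] If a II$_1$--factor $M$ has an entire derivation that is not approximately inner, then $M\cong M*L(\Fb_\infty)$.
\item[(B)] Let $2\le d<\infty$ and $M=W^*(X_1,\ldots,X_d)$, where the self-adjoint elements $X_i$ have conjugate variables, in the sense of~\cite{V98}, given by entire series.
Then there is an isomorphism $M\to M*L(\Fb_\infty)$ that fixes $X_2,\ldots,X_d$.
This applies to $q$--Gaussian systems for all $-1<q<1$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (A) combines Proposition~\ref{prop:entire} and Theorem~\ref{thm:main}.
In (B), the existence of conjugate variables implies that $M$ is a II$_1$--factor~\cite{Da}, and that the $X_i$ are algebraically free and have no eigenvalues~\cite{MSW}.
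The free difference quotient, given by $\partial X_1=1\otimes1$ and $\partial X_i=0$ for $i\ge2$, is entire.
It is not approximately inner, because $X_2\otimes1-1\otimes X_2\op$ is injective.
The automorphisms $\theta_t$ of Proposition~\ref{prop:entire} fix $X_2,\ldots,X_d$, so Theorem~\ref{thm:main} gives the isomorphism.
For $q$--Gaussian systems, Miyagawa and Speicher~\cite{MS} proved that conjugate variables exist and are power series with infinite radius of convergence.
\end{proof}

\section{Subfactors}\label{sec:sub}

In this section we apply the results of \S\ref{sec:fp} to inclusions of finite index.

Let $N\subset M$ be a II$_1$--subfactor of finite index with trace preserving expectation $E$.
Let $\Ac\subset M$ be a finitely generated, weakly dense, unital $*$--subalgebra.
We say that the inclusion is \emph{defined over $\Ac$} if $E(\Ac)\subset\Ac$ and $\Ac$ contains a Pimsner--Popa basis~\cite{PP}, that is, elements $\lambda_1,\ldots,\lambda_r$ with $x=\sum_i\lambda_iE(\lambda_i^*x)$ for all $x\in M$.
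Then $\sum\lambda_i\lambda_i^*=[M:N]$.
Replacing each $\lambda_i$ by $\lambda_i-E(\lambda_i)$ and adjoining $1$, we may assume that $\lambda_1=1$ and $E(\lambda_i)=0$ for $i>1$.

Put $\Bc=\Ac\cap N=E(\Ac)$, which is weakly dense in $N$.
The map $x\mapsto(E(\lambda_i^*x\lambda_l))_{i,l}$ is multiplicative and has $E(x)$ as its first entry.
So $\Bc$ is generated by the entries of the images of the generators of $\Ac$.
Moreover, $E(X^\nu)$ is a sum of at most $r^{|\nu|}$ words of length $|\nu|$ in these entries.
Hence $E(\widehat\Ac)\subset\widehat\Bc$ and $(E\otimes E)(\widehat\Ac^{\mathrm e})\subset\widehat\Bc^{\mathrm e}$.

\begin{thm}\label{thm:sub}
Let $N\subset M$ be a finite index inclusion of II$_1$--factors defined over $\Ac$.
Then $\Ac$ has an entire derivation that is not approximately inner if and only if $\Bc=\Ac\cap N$ has one.
In that case
\[
N\cong N*L(\Fb_\infty)\qquad\text{and}\qquad M\cong M*L(\Fb_\infty).
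\]
\end{thm}
\begin{proof}
Suppose $\partial$ is such a derivation on $\Bc$, with $j$ as in~\eqref{eq:conj}.
For $x\in\Ac$ put
\[
\partial'x=\sum_{i,l}\lambda_i\cdot\partial\big(E(\lambda_i^*x\lambda_l)\big)\cdot\lambda_l^* .
\]
The basis identity shows that $\partial'$ is a derivation.
It satisfies $\partial'(x^*)=(\partial'x)^\dagger$ and $(E\otimes E)\partial'x=\partial(E(x))$.
Hence $\Tr(\partial'x)=\tau(jx)$, so $\partial'$ is entire.
If $\partial'$ were approximately inner, then applying $E\otimes E$ would show that $\partial$ is too.

Conversely, suppose $\partial$ is such a derivation on $\Ac$.
For $a,b\in\Ac$ define a derivation $\Bc\to\widehat\Bc^{\mathrm e}$ by
\[
\partial_{a,b}\,x=(E\otimes E)\big((\partial x)(a\otimes b\op)\big).
\]
Applying~\eqref{eq:conj} to $axb$ gives
\[
\Tr(\partial_{a,b}\,x)=\Tr(a\cdot\partial x\cdot b)=\tau(j_{a,b}\,x)\qquad(x\in\Bc),
\]
where
\[
j_{a,b}=E\big(bja-b\,(\tau\otimes\id)(\partial a)-(\id\otimes\tau)(\partial b)\,a\big)\in\widehat\Bc .
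\]
Also $(\partial_{a,b}\,x)^\dagger=\partial_{b^*,a^*}(x^*)$.
So $\partial_{a,b}+\partial_{b^*,a^*}$ and $i(\partial_{a,b}-\partial_{b^*,a^*})$ are entire.

Suppose that all of these are approximately inner.
Then so is the restriction of $\partial$ to $\Bc$, because
\[
\partial x=\sum_{i,l}(\partial_{\lambda_i,\lambda_l^*}\,x)(\lambda_i^*\otimes\lambda_l\op)\qquad(x\in\Bc).
\]
As $\Bc$ is finitely generated, we can subtract from $\partial$ an inner derivation into $\Uc$ so as to obtain a derivation $D$ on $\Ac$ that vanishes on $\Bc$.
Put $\zeta=\sum_iD(\lambda_i)\cdot\lambda_i^*$.
For $x\in\Ac$,
\begin{align*}
[M:N]\,D(x)+x\cdot\zeta&=\sum_iD(x\lambda_i)\cdot\lambda_i^*\\
&=\sum_{i,l}D(\lambda_l)\cdot E(\lambda_l^*x\lambda_i)\lambda_i^*=\zeta\cdot x .
\end{align*}
Thus $D$ is inner and $\partial$ is approximately inner, a contradiction.
The last assertion follows from Corollary~\ref{cor:entire}(A).
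\end{proof}

\begin{cor}\label{cor:group}
Let $\Ac\subset M$ be one of the following:
\begin{enumerate}
\item[(A)] the algebraic free product of finitely generated, weakly dense, unital $*$--subalgebras of $Q_1$ and $Q_2$, where $M=Q_1*Q_2$, $Q_1$ is diffuse and $Q_2\ne\Cpx$;
\item[(B)] the algebra of polynomials in a $q$--Gaussian system of $2\le d<\infty$ elements, where $-1<q<1$ and $M$ is the factor they generate.
\end{enumerate}
Then every finite index subfactor $N\subset M$ defined over $\Ac$ satisfies $N\cong N*L(\Fb_\infty)$.
So do $M\rtimes\Gamma$ and $M^\Gamma$, for every outer action on $M$ of a finite group $\Gamma$ that leaves $\Ac$ invariant.
\end{cor}
\begin{proof}
In case (A) use the derivation~\eqref{eq:lib}.
Differentiating $\tau(\theta_t(Sx))=\tau(Sx)$ gives~\eqref{eq:conj} with $j=0$, so it is entire.
It is not approximately inner, since an element of $\Uc$ that is central for generators of $Q_1$ is central for $Q_1$, hence zero.
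In case (B) use the derivation from Corollary~\ref{cor:entire}(B).
The inclusion $M\subset M\rtimes\Gamma$ is defined over the algebraic crossed product $\Ac\rtimes\Gamma$, and $M^\Gamma$ is a rescaling of $M\rtimes\Gamma$.
Now apply Theorem~\ref{thm:sub} and Corollary~\ref{cor:rescale}.
\end{proof}

Finally, we return to the inclusions~\eqref{eq:Dyk}.

\begin{thm}\label{thm:Dyk}
Let $\Gc$ be a standard lattice of finite depth.
There are positive numbers $s_1,\ldots,s_m$ and $t_1,\ldots,t_n$ such that, for every II$_1$--factor $Q$ with separable predual, there is a subfactor $P_{-1}\subset P_0$ with standard invariant $\Gc$ and
\begin{align*}
P_0&\cong Q_{s_1}*\cdots*Q_{s_m}*L(\Fb_\infty),\\
P_{-1}&\cong Q_{t_1}*\cdots*Q_{t_n}*L(\Fb_\infty).
\end{align*}
The term $L(\Fb_\infty)$ may be omitted from the first line if $m\ge2$, and from the second if $n\ge2$.
\end{thm}
\begin{proof}
By~\cite[Theorem 4.2]{D02} there is such a subfactor of the form~\eqref{eq:Dyk}, with $a>1-m$ and $b>1-n$.
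Here $a$ and $b$ may be negative, in the sense of~\cite{DR}, where it is shown that the rescaling of $P_0$ by $t$ is
\[
Q_{ts_1}*\cdots*Q_{ts_m}*L(\Fb_{a'}),\qquad a'=t^{-2}(a+m-1)-(m-1).
\]
For small $t$ we have $a'>1$, so this is a free product in the usual sense.
By Theorem~\ref{thm:main} we may replace $L(\Fb_{a'})$ by $L(\Fb_{a'})*L(\Fb_\infty)\cong L(\Fb_\infty)$.
Rescaling back with~\eqref{eq:resc} gives the formula for $P_0$.
The same argument applies to $P_{-1}$, and the last assertion is Theorem~\ref{thm:main} once more.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CS} A.\ Connes, D.\ Shlyakhtenko, {\em $L^2$--homology for von Neumann algebras,} J.\ Reine Angew.\ Math.\ {\bf 586} (2005), 125--168.

\bibitem{Da} Y.\ Dabrowski, {\em A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption,} J.\ Funct.\ Anal.\ {\bf 258} (2010), 3662--3674.

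\bibitem{DI} Y.\ Dabrowski, A.\ Ioana, {\em Unbounded derivations, free dilations, and indecomposability results for II$_1$ factors,} Trans.\ Amer.\ Math.\ Soc.\ {\bf 368} (2016), 4525--4560.

\bibitem{D93} K.\ Dykema, {\em Free products of hyperfinite von Neumann algebras and free dimension,} Duke Math.\ J.\ {\bf 69} (1993), 97--119.

\bibitem{D94} K.\ Dykema, {\em Interpolated free group factors,} Pacific J.\ Math.\ {\bf 163} (1994), 123--135.

\bibitem{D02} K.\ Dykema, {\em Subfactors of free products of rescalings of a II$_1$--factor,} arXiv:math/0203212.

\bibitem{DR00} K.\ Dykema, F.\ R\u adulescu, {\em Compressions of free products of von Neumann algebras,} Math.\ Ann.\ {\bf 316} (2000), 61--82.

\bibitem{DR} K.\ Dykema, F.\ R\u adulescu, {\em Rescalings of free products of II$_1$--factors,} Proc.\ Amer.\ Math.\ Soc.\ {\bf 131} (2003), 1813--1816.

\bibitem{GS} A.\ Guionnet, D.\ Shlyakhtenko, {\em Free monotone transport,} Invent.\ Math.\ {\bf 197} (2014), 613--661.

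\bibitem{IPP} A.\ Ioana, J.\ Peterson, S.\ Popa, {\em Amalgamated free products of weakly rigid factors and calculation of their symmetry groups,} Acta Math.\ {\bf 200} (2008), 85--153.

\bibitem{KV} C.\ Kipnis, S.R.S.\ Varadhan, {\em Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions,} Comm.\ Math.\ Phys.\ {\bf 104} (1986), 1--19.

\bibitem{MSW} T.\ Mai, R.\ Speicher, M.\ Weber, {\em Absence of algebraic relations and of zero divisors under the assumption of full non-microstates free entropy dimension,} Adv.\ Math.\ {\bf 304} (2017), 1080--1107.

\bibitem{MS} A.\ Miyagawa, R.\ Speicher, {\em A dual and conjugate system for $q$--Gaussians for all $q$,} Adv.\ Math.\ {\bf 413} (2023); arXiv:2203.00547.

\bibitem{O} OpenAI, {\em An isomorphism of the free group factors,} preprint (2026), github.com/openai/math.

\bibitem{PT} J.\ Peterson, A.\ Thom, {\em Group cocycles and the ring of affiliated operators,} Invent.\ Math.\ {\bf 185} (2011), 561--592.

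\bibitem{PP} M.\ Pimsner, S.\ Popa, {\em Entropy and index for subfactors,} Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ (4) {\bf 19} (1986), 57--106.

\bibitem{P} S.\ Popa, {\em An axiomatization of the lattice of higher relative commutants of a subfactor,} Invent.\ Math.\ {\bf 120} (1995), 427--445.

\bibitem{PS} S.\ Popa, D.\ Shlyakhtenko, {\em Universal properties of $L(\Fb_\infty)$ in subfactor theory,} Acta Math.\ {\bf 191} (2003), 225--257.

\bibitem{S09} D.\ Shlyakhtenko, {\em Lower estimates on microstates free entropy dimension,} Anal.\ PDE {\bf 2} (2009), 119--146.

\bibitem{S26a} D.\ Shlyakhtenko, {\em On the II$_1$ factors of Fuchsian groups,} arXiv:2609.11074.

\bibitem{S26b} D.\ Shlyakhtenko, {\em On the isomorphism of semicircular algebras,} arXiv:2610.19590.

\bibitem{St} J.\ Stallings, {\em Group theory and three-dimensional manifolds,} Yale University Press, 1971.

\bibitem{V90} D.\ Voiculescu, {\em Circular and semicircular systems and free product factors,} Progr.\ Math.\ {\bf 92}, Birkh\"auser, 1990, 45--60.

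\bibitem{V98} D.\ Voiculescu, {\em The analogues of entropy and of Fisher's information measure in free probability theory, V,} Invent.\ Math.\ {\bf 132} (1998), 189--227.

\bibitem{V02} D.\ Voiculescu, {\em Cyclomorphy,} Int.\ Math.\ Res.\ Not.\ (2002), no.\ 6, 299--332.

\end{thebibliography}

\end{document}
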